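\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Surface free energy and collapse\\ for punctured lattice trees and polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{Mathematics Subject Classifications: 05A16, 82B41, 82D60}

\begin{abstract}
A lattice tree with an attraction between neighbouring vertices is a standard
model of a branched polymer in a poor solvent. It has long been expected to
collapse when the attraction is strong. We prove this on the hypercubic lattice
in every dimension $d\ge2$. For strong attraction, the partition function of
trees with $n$ vertices carries a surface correction $\exp(-\Theta(n^{(d-1)/d}))$,
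and a typical tree has an outer boundary of size $\Theta(n^{(d-1)/d})$. For weak
attraction the correction is only $\exp(-O(\log^2n))$. Hence the surface free
energy is not analytic.

The proof treats the holes of a tree as punctures and majorises them by
independent ones. It also applies to self-attracting self-avoiding polygons on
the Manhattan lattice, which at strong attraction are shown to have diameter of
order $\sqrt n$.
\end{abstract}

\section{Introduction}

A polymer in a poor solvent contracts from an open coil to a dense globule.
To prove that the usual lattice models do so is an old problem of combinatorics
and statistical mechanics. For branched polymers, a standard model is a lattice
tree with a reward $e^\beta$ for each pair of neighbouring vertices not joined by
an edge. The collapse of branched polymers has been studied numerically for four
decades \cite{DH,GF,MJ}. The general rigorous results concern the existence and
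convexity of the limiting free energy, together with bounds on it \cite{M90,J15}.
Collapse has been proved for partially directed and prudent walks
\cite{BGW,CNP,PT}, and for animals with the special weights of percolation
\cite{KS}. To our knowledge it has not been proved for lattice trees at any finite
$\beta$.

Here we give such a proof on $\Z^d$, for all $d\ge2$. If $Z_n$ is the partition
function and $\lambda$ its growth constant, we show that
\[
Z_n\lambda^{-n}=
\begin{cases}
\exp\big(-O(\log^2 n)\big)&\text{for small }\beta\ge0,\\[2pt]
\exp\big(-\Theta(\beta n^{(d-1)/d})\big)&\text{for large }\beta,
\end{cases}
\]
and that in the second case a typical tree is compact. The second line is a
surface term of the kind predicted for collapsed polymers by Owczarek, Prellberg
and Brak \cite{OPB}. The transition is thus established through the surface free
energy. We do not prove that the bulk free energy $\log\lambda$ is singular, nor
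that the two regimes meet at a single point.

One step of our proof parallels an idea of Richard, Jensen and Guttmann \cite{RJG}. They
bound the number of polygons with $r$ punctures by letting the punctures range
independently over the enclosed area. Each puncture contributes the area times the
total weight of a single puncture. After summation over $r$, the punctures merely
shift the area fugacity. We treat the holes of a dense
tree as punctures and majorise them similarly. The difficulty is that the weight of a single puncture is now unknown,
because it involves the trees that could have filled it. We bound this weight by
Shearer's entropy inequality \cite{CGFS}, assuming that the mean density is high.
The majorisation then returns a still higher density, and convexity closes the
argument. Writing the weight of a hole as a ratio of partition functions is the
device of Peierls and of Pirogov--Sinai theory \cite{PS,Z}, but we need no cluster
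expansion.

Section~\ref{sec:punc} defines punctured trees and collects the counting
estimates that we use. Section~\ref{sec:models} introduces the attraction and
reviews what is expected and known. Section~\ref{sec:trees} contains the results
for trees, and Section~\ref{sec:man} extends the strong attraction result to
polygons. Open questions are discussed in the final section.

\section{Punctured trees}\label{sec:punc}

We work on $\Z^d$ with $d\ge2$ and put $\sigma=(d-1)/d$. The letter $C$ denotes
positive constants that depend only on $d$. For a finite set $Y\subset\Z^d$, let
$\partial Y$ be the set of lattice edges with exactly one end in $Y$. In every
dimension we call $|Y|$ the \emph{area} and $|\partial Y|$ the \emph{perimeter}
of $Y$. For a subgraph, these symbols refer to its vertex set.

A \emph{lattice tree} $T$ is a finite connected acyclic subgraph of $\Z^d$. Its
\emph{punctures} are the finite connected components of the set of sites not in
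$T$. Its \emph{hull} $W(T)$ consists of its vertices and all its punctures. Thus
$\partial T$ is the disjoint union of the outer boundary $\partial W(T)$ and the
boundaries of the punctures. A finite non-empty set is \emph{solid} if both it
and its complement are connected. Hulls and punctures are solid.

The following estimates are standard. See \cite{LM,BB} for part {\it iii)}.

\begin{fact}\label{fact}
{\it i)} Up to translation, there are at most $(2de)^n$ trees with $n$ vertices.\\
{\it ii)} Every finite set satisfies $|\partial Y|\ge2d|Y|^\sigma$. If $Y$ is
connected and the smallest cube containing it has $\ell$ sites along each side,
then $|\partial Y|\ge2\ell$.\\
{\it iii)} There is $\kappa=\kappa(d)>0$ such that at most $e^{\kappa k}$ solid
sets of perimeter $k$ contain a given site.
\end{fact}

\section{Self-attracting trees and their expected behaviour}\label{sec:models}

A \emph{contact} of $T$ is a pair of neighbouring vertices of $T$ that is not an
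edge of $T$. The number $c(T)$ of contacts satisfies
\begin{equation}\label{contacts}
c(T)=(d-1)|T|+1-\tfrac12|\partial T|.
\end{equation}
For $\beta\ge0$ let $Z_n=\sum_{|T|=n}e^{\beta c(T)}$. Sums over trees are taken up
to translation unless their position is specified. Let $\mathbb P_n$ be the law
that gives $T$ the probability $e^{\beta c(T)}/Z_n$.

Given two trees, place the lexicographically first vertex of the second one step
in the first coordinate direction from the last vertex of the first, and join
these two vertices. This creates no contact, and the two trees can be recovered
from their sizes. Hence $Z_{n+m}\ge Z_nZ_m$, and $\lambda=\lim Z_n^{1/n}$ exists.
Fact~\ref{fact} gives $\lambda\le2d\,e^{1+(d-1)\beta}$. The numbers
$u_n=Z_n\lambda^{-n}$ satisfy
\begin{equation}\label{super}
u_n\le1,\qquad u_{n+m}\ge u_nu_m,\qquad u_n^{1/n}\to1 .
\end{equation}

In the swollen phase, $u_n$ should decay as a power of $n$. In the collapsed phase
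the tree should form a droplet, whose surface makes $-\log u_n$ of order
$n^\sigma$. The two phases are therefore distinguished by the \emph{surface free
energy}
\[
\tau(\beta)=\liminf_{n\to\infty}\,-n^{-\sigma}\log u_n .
\]
For $\beta=0$, Janse van Rensburg \cite{J92} proved that $u_n\ge e^{-C\log^2n}$,
so that $\tau(0)=0$. Surface order decay is known for finite clusters of
percolation at high density \cite{KS}, but those weights favour cycles and do not
include trees. A direct low temperature expansion for trees meets an obstacle.
A fully occupied region carries a uniform spanning tree, whose correlations decay
only as a power of the distance, so punctures interact at long range.

It is convenient to weight the perimeter instead of the contacts. Put $b=\beta/2$
and $w_t(T)=e^{t|T|-b|\partial T|}$, where $t$ is the logarithm of an area
fugacity. By Eq.~(\ref{contacts}),
\begin{equation}\label{grand}
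\sum_{|T|=n}w_t(T)=e^{-\beta}e^{(t-t_c)n}u_n,\qquad t_c=(d-1)\beta-\log\lambda .
\end{equation}

\section{Collapse of punctured trees}\label{sec:trees}

We first outline this section. In Subsection~\ref{sec:r} we confine the polymer to
a box and bound the probability of $r$ given punctures. The bound involves the
weight of a single puncture, which is estimated in Subsection~\ref{sec:one}. In
Subsection~\ref{sec:coex} we sum over $r$ and deduce that a dense phase coexists
with the empty lattice. This yields the result for strong attraction in
Subsection~\ref{sec:strong}. Weak attraction is treated separately in
Subsection~\ref{sec:weak}.

\subsection{Forests with $r$ punctures}\label{sec:r}

Let $\Lambda\subset\Z^d$ be finite. A \emph{wired forest} in $\Lambda$ is an acyclic
subgraph $\xi$ of $\Lambda$, possibly empty, in which every component has a vertex
with a neighbour outside $\Lambda$. One should think of the outside of $\Lambda$
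as occupied. Let $U=U(\xi)$ be the set of sites of $\Lambda$ not in $\xi$. The
components of $U$ are the punctures of $\xi$. Put
\[
w_t(\xi)=e^{t|\xi|-b|\partial U|},\qquad \Xi_t(\Lambda)=\sum_\xi w_t(\xi).
\]
A random wired forest is always chosen with probability
$w_t(\xi)/\Xi_t(\Lambda)$. If $\Lambda$ is a cube $B_M$ with $M^d$ sites, every
puncture is solid. Indeed, each component of $\xi$ is adjacent to the outside of
the cube, and each other puncture is adjacent to $\xi$ or to the outside.

\begin{lem}\label{lem:ratio}
For $Y\subset\Lambda$, the probability that $Y$ is a union of punctures is at most
$e^{-b|\partial Y|}/\Xi_t(Y)$.
\end{lem}

\begin{proof}
Let $Y$ be a union of punctures of $\xi$, and let $\zeta$ be a wired forest in $Y$.
Every site adjacent to $Y$ and not in $Y$ lies in $\xi$ or outside $\Lambda$. So
each component of $\zeta$ that is not adjacent to the outside of $\Lambda$ can be
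joined to $\xi$ by a single edge. Choose the first such edge in a fixed order.
The result is a wired forest $\xi'$ in $\Lambda$, from which $\zeta$ and $\xi$ are
recovered by restriction to $Y$ and to $\Lambda\setminus Y$. Its vacant set
consists of the two non-adjacent parts $U(\xi)\setminus Y$ and $U(\zeta)$. Hence
$w_t(\xi')=w_t(\xi)w_t(\zeta)e^{b|\partial Y|}$. Now sum over $\xi$ and $\zeta$.
\end{proof}

Define $p_M(t)=M^{-d}\log\Xi_t(B_M)$ and the \emph{pressure}
$P(t)=\limsup_{M\to\infty}p_M(t)$. These functions are finite, convex and
non-decreasing, and $p_M'(t)$ is the mean density of occupied sites. The empty
forest and a spanning tree show that $P(t)\ge\max(0,t)$. Counting all subgraphs
shows that $P(0)\le C$. We write $P'_\pm$ for the one-sided derivatives.

\subsection{The weight of a puncture of arbitrary size}\label{sec:one}

We use two properties of the entropy $H$. First, for positive weights $w$ on a
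finite set and any random element $\xi$ of that set,
\begin{equation}\label{gibbs}
\log\textstyle\sum w\ \ge\ H(\xi)+\E\log w(\xi),
\end{equation}
with equality if the law of $\xi$ is proportional to $w$. Second, Shearer's
inequality \cite{CGFS} concerns a finite family $X$ of discrete random variables.
If the index sets $S_i$ cover every index at least $k$ times, then
$kH(X)\le\sum_iH(X_{S_i})$.

\begin{lem}\label{lem:fill}
Let $0<\eps<1$, and assume that $P'_+(t)\ge1-\eps$. Then every finite set $Y$
satisfies
\[
\Xi_t(Y)\ge\exp\big(P(t)|Y|-(\eps b+1)|\partial Y|\big).
\]
\end{lem}

\noindent{\bf Remarks.} {\it i)} The coefficient of the area is exactly $P(t)$,
whatever the shape of $Y$. Any loss in it would be fatal for large punctures.\\
{\it ii)} The hypothesis concerns only the mean density. No decay of correlations
is required.

\begin{proof}
Fix $t'>t$, and let $M\to\infty$ along a sequence with $p_M(t')\to P(t')$. Let
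$\xi$ be a random wired forest in $B_M$ at parameter $t'$. By convexity,
$p_M'(t')\ge(p_M(t')-p_M(t))/(t'-t)$. The lower limit of the right side is at least
$P'_+(t)$, so
\begin{equation}\label{vac}
\limsup M^{-d}\,\E|U|\le\eps .
\end{equation}

There are $M^d+O(M^{d-1})$ translates $Y+a$ contained in $B_M$, and $O(M^{d-1})$
further ones that meet $B_M$. Here the implied constants may depend on $Y$, $t'$
and $b$. For $Y+a\subset B_M$, let $\xi^a$ be the restriction of $\xi$ to $Y+a$.
It is a wired forest in $Y+a$, since each of its components either is left by an
edge of $\xi$ or is a whole component of $\xi$.

Attach to each site a variable recording whether it is occupied and which of its
$d$ edges in the positive directions belong to $\xi$. The variables in $Y+a$ are
determined by $\xi^a$ and the states of the edges of $\partial(Y+a)$. Every site
lies in exactly $|Y|$ translates of $Y$. Shearer's inequality therefore gives
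\begin{equation}\label{sum1}
\sum_aH(\xi^a)\ge|Y|H(\xi)-M^d|\partial Y|\log2-O(M^{d-1}),
\end{equation}
where the sum is over the translates contained in $B_M$. Similarly,
\begin{equation}\label{sum2}
\sum_a|\xi^a|=|Y||\xi|+O(M^{d-1}).
\end{equation}
An edge of $\partial U(\xi^a)$ is either an edge of $\partial U$ with both ends in
$Y+a$, or an edge of $\partial(Y+a)$ whose inner end is vacant. Hence
\begin{equation}\label{sum3}
\sum_a|\partial U(\xi^a)|\le|Y||\partial U|+|\partial Y||U| .
\end{equation}
Apply Eq.~(\ref{gibbs}) to each $\xi^a$ and sum over $a$. Then use
Eqs.~(\ref{sum1})--(\ref{sum3}) and the case of equality in Eq.~(\ref{gibbs}) for
$\xi$. We obtain
\[
M^d\log\Xi_{t'}(Y)\ge|Y|\log\Xi_{t'}(B_M)
-|\partial Y|\big(M^d\log2+b\,\E|U|\big)-O(M^{d-1}).
\]
Divide by $M^d$ and use Eq.~(\ref{vac}). This proves the inequality at $t'$, and
we let $t'\searrow t$.
\end{proof}

From now on put $D=1+2d^2$ and $\eps=1/(40D)$. Since $P(t)\ge\max(0,t)$, the slope
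of $P$ tends to zero at $-\infty$ and eventually exceeds $1-\eps$. So there is a
number $t_*$ with
\begin{equation}\label{tstar}
P'_-(t_*)\le1-\eps\le P'_+(t_*).
\end{equation}
Convexity gives $P(0)\ge P(t_*)-(1-\eps)t_*$, and hence $t_*\ge-C$.

Until Subsection~\ref{sec:weak} we assume that $b$ exceeds a constant depending
only on $d$. Lemma~\ref{lem:fill} will be used only in the form
\begin{equation}\label{fill}
\Xi_{t_*}(Y)\ge\exp\Big(P(t_*)|Y|-\frac{b}{4D}|\partial Y|\Big).
\end{equation}
We may also assume that $b\ge4\kappa+4$ and that
\begin{equation}\label{eta}
\eta:=\sum_{k\ge1}e^{(\kappa-b/2)k}\le\eps/4 .
\end{equation}
By Fact~\ref{fact}, $\eta$ bounds the sum of $e^{-b|\partial Y|/2}$ over all solid
sets containing a given site. It plays the part of the critical weight of a single
puncture in \cite{RJG}.

Areas and perimeters of distinct punctures add. Lemma~\ref{lem:ratio} and
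Eq.~(\ref{fill}), applied to their union, give the following majorisation by
independent punctures.

\begin{prop}\label{prop:indep}
For a random wired forest in $B_M$ at parameter $t_*$, the probability that $r$
distinct sets $Y_1,\dots,Y_r$ are all punctures is at most
\[
\prod_{i=1}^r\exp\big(-P(t_*)|Y_i|-\tfrac b2|\partial Y_i|\big).
\]
\end{prop}

\subsection{Coexistence with the empty lattice}\label{sec:coex}

\begin{prop}\label{prop:zero}
We have $P(t_*)=0$ and $|t_*|\le C$.
\end{prop}

\begin{proof}
Suppose that $s:=P(t_*)>0$. For a random wired forest in $B_M$ at parameter $t_*$,
expand
\[
e^{s|U|}=\prod_{Y\text{ puncture}}\big(1+(e^{s|Y|}-1)\big)
\]
as a sum over sets of $r$ punctures. Apply Proposition~\ref{prop:indep}, and drop
the requirement that the punctures be distinct and non-adjacent. Since
$1-e^{-x}\le x$, we find
\[
\E\,e^{s|U|}\le\sum_{r\ge0}\frac1{r!}
\Big(s\sum_{Y\subset B_M\text{ solid}}|Y|\,e^{-b|\partial Y|/2}\Big)^r
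\le e^{s\eta M^d}.
\]
The left side equals $e^{sM^d}\,\Xi_{t_*-s}(B_M)/\Xi_{t_*}(B_M)$. Hence
$P(t_*-s)\le P(t_*)-(1-\eta)s$. By convexity $P'_-(t_*)\ge1-\eta>1-\eps$, which
contradicts Eq.~(\ref{tstar}). So $P(t_*)=0$. Since $P(t)\ge t$, it follows that
$-C\le t_*\le0$.
\end{proof}

Thus a dense phase and the empty lattice have the same pressure at $t_*$. This
allows us to fill the exterior of a finite tree as if it were one more puncture.

\begin{prop}\label{prop:hull}
For a solid set $W$, let $G(W)$ be the sum of $w_{t_*}(T)$ over the trees with hull
$W$. Then $G(W)\le e^{-b|\partial W|/2}$.
\end{prop}

\begin{proof}
Translate $W$ into $\{1,\dots,\ell\}^d$, with $\ell$ minimal, and consider the cell
$Q=\{0,\dots,\ell\}^d$. Let $R$ consist of the segment
$\{(i,0,\dots,0):0\le i\le\ell\}$ and the inner sites of a shortest path in $Q$
from $W$ to this segment. Then $R$ is disjoint from $W$, and by Fact~\ref{fact},
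\[
|R|\le d(\ell+1)\le d|\partial W|.
\]
The end of the path in $W$ has a neighbour outside $W$. It is therefore a vertex
of every tree with hull $W$.

Tile a cube $B$ by $N^d$ copies of $Q$. In each cell choose a tree with hull the
copy of $W$, and join it to the segment along the path. Join the segments of
consecutive cells end to end. This gives a wired forest in $B$. The set $Y$ of
sites of $B$ lying in no copy of $W\cup R$ is a union of its punctures. Its other
punctures are those of the chosen trees. The total weight of these forests is
\[
\big(G(W)\,e^{b|\partial W|+t_*|R|}\big)^{N^d}e^{-b|\partial Y|}.
\]
Lemma~\ref{lem:ratio} then gives
\[
\big(G(W)\,e^{b|\partial W|+t_*|R|}\big)^{N^d}\le\Xi_{t_*}(B)/\Xi_{t_*}(Y).
\]
We have $\log\Xi_{t_*}(B)\le o(N^d)$ by Proposition~\ref{prop:zero}. Moreover
\[
|\partial Y|\le|\partial B|+N^d(|\partial W|+2d|R|)\le o(N^d)+N^dD|\partial W|.
\]
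Insert Eq.~(\ref{fill}) and let $N\to\infty$. We obtain
$\log G(W)\le(-b+d|t_*|+b/4)|\partial W|$. The assertion follows for large $b$,
because $|t_*|\le C$.
\end{proof}

\subsection{Strong attraction}\label{sec:strong}

\begin{theorem}\label{thm:strong}
Let $d\ge2$. There are constants $\beta_2$, $C$ and $K$, depending only on $d$,
such that for $\beta\ge\beta_2$ and $n\ge16$,
\[
e^{-C\beta n^\sigma}\le Z_n\lambda^{-n}\le e^{-\beta n^\sigma/4}
\qquad\text{and}\qquad
\mathbb P_n\big(|\partial W(T)|\ge Kn^\sigma\big)\le e^{-\beta n^\sigma}.
\]
\end{theorem}

\noindent{\bf Remarks.} {\it i)} No tree has an outer boundary smaller than
$2dn^\sigma$, so the typical outer boundary has the least possible order. For
$d=2$, Fact~\ref{fact} shows that the diameter is of order $\sqrt n$.\\
{\it ii)} In every dimension, the tree is concentrated on the scale $n^{1/d}$.
To see this, tile $\Z^d$ by cubes of side $h=\lfloor\delta n^{1/d}/K\rfloor$, with
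$\delta>0$ fixed. A set filling at most half of such a cube has area at most $h$
times its number of boundary edges inside the cube. If $|\partial W|<Kn^\sigma$,
the cubes at most half filled by $W$ therefore contain at most $\delta n$ vertices
of $T$. Since $|W|\le Cn$ by Fact~\ref{fact}, there are only $O(\delta^{-d})$ other
cubes.

\begin{proof}
Proposition~\ref{prop:hull} and Fact~\ref{fact} give, for all $k>0$,
\begin{equation}\label{tail}
\sum_{T:\,|\partial W(T)|\ge k}w_{t_*}(T)\le\sum_{j\ge k}e^{(\kappa-b/2)j}\le e^{-bk/4}.
\end{equation}
In particular the total weight of all trees is finite. By Eqs.~(\ref{super}) and
(\ref{grand}), $t_*\le t_c$.

Next consider a random wired forest in $B_M$ at parameter $t_*$. By
Proposition~\ref{prop:indep}, each site is vacant with probability at most $\eta$.
So the forests with at least $M^d/2$ vertices carry at least half of the weight
$\Xi_{t_*}(B_M)$, and this weight is at least $e^{-C\beta M^{d-1}}$ by
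Eq.~(\ref{fill}). Surround $B_M$ by a layer of sites that completes it to a cube
of side $M+2$. Fix a spanning tree of this frame, and join each component of the
forest to it by one edge. Different forests give different trees, even up to
translation. The weight changes by a factor of at least $e^{-C\beta M^{d-1}}$.
By Eq.~(\ref{grand}),
\begin{equation}\label{window}
\sum_{M^d/2\le m\le(M+2)^d}e^{(t_*-t_c)m}u_m\ge e^{-C\beta M^{d-1}}\qquad(M\ge1).
\end{equation}
As $u_m\le1$, this excludes $t_*<t_c$. Hence $t_*=t_c$.

A tree with $n$ vertices has $|\partial W(T)|\ge2dn^\sigma$. Eqs.~(\ref{grand}) and
(\ref{tail}) thus give $u_n\le e^{\beta-\beta dn^\sigma/4}$, which implies the upper
bound for $n\ge16$.

For the lower bound put $a=4^{-d}/2$. We claim that for every $N\ge1$ there is an
integer $m\in[aN,N]$ with $u_m\ge e^{-C\beta N^\sigma}$. For $N\ge3^d$, take the
largest term in Eq.~(\ref{window}) with $M=\lfloor N^{1/d}\rfloor-2$. For smaller
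$N$, take $m=1$, where $u_1=1/\lambda$. Lemma~\ref{lem:greedy} in the appendix now
gives $u_n\ge e^{-C\beta n^\sigma}$ for all $n$.

Finally, Eqs.~(\ref{grand}) and (\ref{tail}) bound the probability in the theorem
by $e^{\beta-\beta Kn^\sigma/8}/u_n$. This is at most $e^{-\beta n^\sigma}$ for
$K=8(C+2)$.
\end{proof}

\subsection{Weak attraction}\label{sec:weak}

\begin{theorem}\label{thm:weak}
Let $d\ge2$ and $\beta_1=1/(8d^2e^{d+1})$. There are constants $C$ and $K$,
depending only on $d$, such that for $0\le\beta\le\beta_1$ and $n\ge2$,
\[
e^{-C\log^2n}\le Z_n\lambda^{-n}\le1 .
\]
Moreover, with $\mathbb P_n$-probability at least $1-1/n$, the deletion of any edge
leaves two subtrees with at most $K\log^2n$ contacts between them.
\end{theorem}

\noindent{\bf Remarks.} {\it i)} By Theorems~\ref{thm:strong} and \ref{thm:weak},
$\tau(\beta)=0$ on $[0,\beta_1]$, while $\beta/4\le\tau(\beta)\le C\beta$ for
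$\beta\ge\beta_2$. So $\tau$ is not analytic on $(0,\infty)$.\\
{\it ii)} As in \cite{J92}, we cut the tree at an edge. For $\beta>0$ this loses
the energy of all contacts between the two parts. We recover the loss by growing
leaves on one part at sites freed by the other.

\begin{proof}
Put $\omega(T)=\lambda^{-|T|}e^{\beta c(T)}$ and $\theta=4d\beta_1$. Since
$\beta\le1$, we have $\lambda\le2de^d$, and so $\lambda\theta\le1/e$.

Let $|T|=n$. Deleting an edge $xy$ leaves trees $A\ni x$ and $B\ni y$. If there
are $k$ contacts between them, then $\omega(T)=\omega(A)\omega(B)e^{\beta k}$. Let
$S$ be the set of vertices of $A$ with a neighbour in $B$, so that $k\le2d|S|$. Put
$r=\lfloor\theta|S|\rfloor$. For a subset $R\subset S$ of size $r$, form $B_R$ by
attaching each site of $R$ as a leaf to its first neighbour in $B$. No contact of
$B$ is destroyed, and $\binom{|S|}{r}\ge\theta^{-r}$. Hence
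\[
\sum_R\omega(B_R)\ge(\lambda\theta)^{-r}\omega(B)\ge e^{2\beta_1k-1}\omega(B),
\]
and therefore
\begin{equation}\label{cut}
\omega(T)\,e^{\beta_1k}\le e\sum_R\omega(A)\,\omega(B_R).
\end{equation}
Suppose that $A$ and $B_R$ are known up to separate translations. Their relative
position is fixed by $x\in A$, $y\in B_R$ and the direction from $x$ to $y$. Then
$R$ is the set of their common sites, and $T$ is determined. So each pair of
translation classes arises from at most $2dn^2$ triples $(T,xy,R)$.

Every tree has a vertex all of whose branches have at most $n/2$ vertices. Take
for $A$ the largest of these branches, so that $n/(4d)\le|A|\le n/2$. With
$a=1/(8d)$, the sizes $j=|A|$ and $l=|B_R|\le n-(1-\theta)j$ satisfy
\begin{equation}\label{range}
an\le j,l\le(1-a)n,\qquad j+l\ge n .
\end{equation}
Summing Eq.~(\ref{cut}) over $T$ gives $u_n\le2de\,n^4\max u_ju_l$, where the
maximum is over the range (\ref{range}). The numbers $v_n=2de\,a^{-8}n^4u_n$ thus
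satisfy $v_n\le\max v_jv_l$ for $n\ge2$.

For each $N\ge1$, some integer $m\in[aN,N]$ has $v_m\ge1$. Otherwise there is
$\delta>0$ with $v_m\le e^{-\delta m}$ throughout this interval. By induction the
same bound then holds for all $m>N$, contrary to $u_m^{1/m}\to1$. So we can apply
Lemma~\ref{lem:greedy} with $f(N)=C+4\log N$, which proves the lower bound.

Finally, sum Eq.~(\ref{cut}) over all trees and all their edges, and use
$u_ju_l\le1$. The mean of $\sum_{xy}e^{\beta_1k}$ under $\mathbb P_n$ is at most
$2de\,n^4/u_n$. Markov's inequality gives the last assertion.
\end{proof}

\section{Collapse of punctured polygons}\label{sec:man}

Colour the faces of the square lattice like a chessboard, and direct every edge so
that its black face lies on its right. The directed line graph of this lattice is
the \emph{Manhattan lattice}. An $n$-step self-avoiding polygon on the Manhattan
lattice is thus the same as a closed directed trail $\gamma$ with $n$ edges, and we
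work with trails. Such a trail turns at every vertex, and $n$ is a multiple of
four. Each vertex visited twice accounts for two contacts of the polygon, and there
are no other contacts. A reflection exchanges clockwise and anticlockwise
polygons, so we count only clockwise ones. In this section, $Z_n$ is the sum of
$e^{\beta c(\gamma)}$ over these polygons, up to translations that preserve the
colours, and $\lambda$ is its growth constant.

\begin{theorem}\label{thm:man}
There are constants $\beta_2$, $C$ and $K$ such that, for $\beta\ge\beta_2$ and all
positive multiples $n$ of four,
\[
e^{-C\beta\sqrt n}\le Z_n\lambda^{-n}\le e^{-\beta\sqrt n/2}.
\]
With probability at least $1-e^{-\beta\sqrt n}$, the diameter of the polygon is at
most $K\sqrt n$.
\end{theorem}

\noindent{\bf Remark.} At $\beta=\frac12\log2$, the numbers
$2^{-n}e^{\beta c(\gamma)}$ are the probabilities of cluster boundaries in critical
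bond percolation \cite{Br}. These boundaries have infinite mean length, so the
upper bound fails there.

\begin{proof}
We supply the ingredients of Subsections~\ref{sec:r}--\ref{sec:strong}, with
$d=2$.

\emph{Area and perimeter.} A \emph{region} $Y$ is a finite set of edges with equal
in-degree and out-degree at every vertex. It is a union of closed trails, so it
has equally many edges in each of the four directions. Call this number $|Y|$, and
let $\partial Y$ be the set of vertices of degree two in $Y$. A \emph{square} is
the set of four edges round a face. The squares of one colour, adjacent when they
share a vertex, form a copy of $\Z^2$. For a union of such squares, $|Y|$ and
$|\partial Y|$ are the area and perimeter of Section~\ref{sec:punc}. Since
$c(\gamma)=4|\gamma|-|\partial\gamma|$, we put $b=\beta$ and
$w_t(\gamma)=e^{t|\gamma|-b|\partial\gamma|}$. Then Eq.~(\ref{grand}) holds without
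the factor $e^{-\beta}$, with $u_m=Z_{4m}\lambda^{-4m}$ and
$t_c=4\beta-4\log\lambda$.

\emph{Punctures and hulls.} Rounding off its corners turns $\gamma$ into a simple
closed curve. Every component of unused edges lies on one side of this curve. At a
vertex visited once, the two unused edges belong to a common square. This square
is black if they lie to the left of $\gamma$, and white otherwise. So each
component is a union of squares of one colour. The finite components are the
punctures, and each is solid in the lattice of its colour. The infinite component
lies to the left. Its complement, the hull, is therefore a solid set of black
squares.

Two edge-disjoint closed trails with a common vertex can be \emph{spliced} into
one, by exchanging their continuations at that vertex. Placing two hulls in
lexicographic succession and splicing gives $Z_{n+m}\ge Z_nZ_m$. Hence $\lambda$
exists, $\lambda\le2e^\beta$, and Eq.~(\ref{super}) holds.

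\emph{Wired configurations.} A wired configuration in a region $\Lambda$ is a
family $\xi$ of edge-disjoint closed trails in $\Lambda$, each passing through
$\partial\Lambda$. With $U$ the set of unused edges of $\Lambda$, define $w_t(\xi)$
and $\Xi_t$ as before. Lemma~\ref{lem:ratio} holds with the same proof, where a
trail in $Y$ that avoids $\partial\Lambda$ is spliced to $\xi$ at a vertex of
$\partial Y$.

Let $B_M$ be an $M\times M$ block of black squares. Splicing all trails to an Euler
circuit of the surrounding frame of black squares gives a clockwise polygon with
the same punctures. So the punctures of a wired configuration in $B_M$ are solid
sets of either colour. We have $P(t)\ge\max(0,t)$ and $P(0)\le4\log3$. In
particular $t_*\ge-5$.

\emph{Filling a region.} We show that, for $t=t_*$ and every region $Y$,
Lemma~\ref{lem:fill} holds with $8\eps b+28$ in place of $\eps b+1$. Choose $t'$,
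$M$ and $\xi$ as in its proof. Decompose each puncture into squares of its colour,
and call these squares vacant. The trails and the vacant squares pair the incoming
with the outgoing edges at every vertex of $B_M$.

For $Y+a\subset B_M$, keep this pairing at the vertices of degree four in $Y+a$,
and use the only possible pairing at those of degree two. This decomposes $Y+a$
into closed trails. Delete those that are vacant squares, and call the rest
$\xi^a$. A trail of the decomposition that avoids $\partial(Y+a)$ is a vacant
square or a trail of $\xi$. The latter is impossible, because trails of $\xi$ pass
through $\partial B_M$. So $\xi^a$ is a wired configuration in $Y+a$.

Attach to each edge a variable recording whether $\xi$ omits it, turns left after
it, or turns right after it. Every edge lies in exactly $|Y|$ translates of $Y$.
The variables in $Y+a$ can be read from $\xi^a$, except for at most
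$16|\partial Y|$ edges on squares that meet $\partial(Y+a)$. So Eq.~(\ref{sum1})
holds with $16\log3$ in place of $\log2$.

The area of $\xi^a$ exceeds that of $\xi\cap(Y+a)$ by at most $2|\partial Y|$.
Since $t'>-5$, this lowers $\log w_{t'}(\xi^a)$ by at most $10|\partial Y|$.

A vertex of $\partial U(\xi^a)$ either is a vertex of $\partial U$ with degree four
in $Y+a$, or lies on a vacant square that meets $\partial(Y+a)$. A given vertex has
degree four in at most $|Y|$ translates. A given vertex of $\partial Y$ lands on a
given square for two translations. So Eq.~(\ref{sum3}) holds with
$8|\partial Y||U|$ as its last term. As $16\log3+10<28$, the claimed form of
Lemma~\ref{lem:fill} follows. Since $8\eps<1/(4D)$, it again implies
Eq.~(\ref{fill}) for large $b$.

\emph{Conclusion.} Propositions~\ref{prop:indep} and \ref{prop:zero} follow as
before. The two colours replace $\eta$ by $2\eta$, which is still less than $\eps$.
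In Proposition~\ref{prop:hull}, the sets $W$ and $R$ consist of black squares. We
splice an Euler circuit of each copy of $R$ to the polygon in its cell and to the
circuit in the next cell. The weights are computed as before. The proof of
Theorem~\ref{thm:strong} then applies with the frame described above. A polygon of
length $n$ has $|\partial W|\ge4\sqrt{n/4}$, so Eq.~(\ref{tail}) gives the stated
upper bound. The bound on the diameter follows from that on $|\partial W|$ by
Fact~\ref{fact}.
\end{proof}

\section{Conclusion}

We have shown that self-attracting lattice trees pass from a phase without surface
free energy to a compact phase with positive surface free energy, in every
dimension $d\ge2$ (Theorems~\ref{thm:strong} and \ref{thm:weak}). Polygons on the
Manhattan lattice have a compact phase of the same kind (Theorem~\ref{thm:man}).
Both proofs of compactness rest on majorising the punctures by independent ones,
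whose weights are controlled by their area and perimeter alone.

Several finer questions remain open. We have not shown that
$n^{-\sigma}\log u_n$ converges in the compact phase, or that the droplet has a
limit shape. For $d\ge3$ our estimates do not exclude a few thin protrusions
longer than $n^{1/d}$. The expected singularity of $\log\lambda$ at a single
transition point is also unproved.

The method does not cover ordinary self-avoiding walks and polygons on $\Z^d$, for
which the rigorous results known to us concern weak attraction \cite{HH}. A walk
alternates between even and odd sites. A puncture with a surplus of one parity
therefore cannot be filled completely, and the remaining vacancies may cost as
much as its original boundary. An analogue of Lemma~\ref{lem:fill} would have to
rearrange the walk outside the puncture as well.

\section*{Appendix}

The following elementary lemma turns lower bounds at well spread sizes into a lower
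bound at every size.

\begin{lem}\label{lem:greedy}
Let positive numbers $u_n$ satisfy $u_{n+m}\ge u_nu_m$. Let $0<a<1$, and let
$f\ge0$ be non-decreasing on $[1,\infty)$. Assume that for every integer $N\ge1$
there is an integer $m\in[aN,N]$ with $u_m\ge e^{-f(N)}$. Then
\[
-\log u_n\le\sum_{i\ge0:\ (1-a)^in\ge1}f\big((1-a)^in\big).
\]
\end{lem}

\begin{proof}
Put $N_0=n$. While $N_i\ge1$, choose $m_i$ for $N_i$ as in the assumption, and put
$N_{i+1}=N_i-m_i$. Then $N_i\le(1-a)^in$ and $n=\sum_im_i$. Hence
$u_n\ge\prod_iu_{m_i}\ge\prod_ie^{-f(N_i)}$.
\end{proof}

\end{document}
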